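# VORTEX DYNAMICS OF $T=0$ BCS CONDENSATES

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that well-separated vortices in a two-dimensional $T=0$ BCS superfluid obey Kirchhoff's point-vortex equations. The starting point is the time-dependent Bogoliubov–de Gennes equation at fixed density and coupling. No gradient expansion, spectral gap or symmetry is assumed in the vortex cores. The initial state need only have asymptotically minimal energy for its vortex positions. We compute this energy to order one and show that it is attained.

## Introduction

A Schrödinger description of a superfluid makes a sharp prediction about vortices. Each is carried by the flow of the others, so a vortex and an antivortex travel side by side instead of falling together. Stone [1], and Aitchison, Ao, Thouless and Zhu [2], argued that a $T=0$ BCS condensate obeys a Schrödinger equation at long wavelengths. These derivations expand in slow variations. As [1] points out, such an expansion does not cover a vortex, whose motion was inferred from a Berry phase [3].

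Later work has approached the question from three sides. The gradient expansion has been carried further [4], but it still fails in a core. The force on a vortex has been calculated under adiabatic or quasiclassical assumptions about the core states [5]. Rigorous work has derived the Gross–Pitaevskii equation from Bogoliubov–de Gennes (BdG) dynamics in the dilute limit of tightly bound pairs [6], and a Vlasov equation in a semiclassical limit [7]. Kirchhoff's law is a theorem for the Gross–Pitaevskii equation itself [8,9]. To our knowledge it has not been proved for BdG dynamics, where no such equation holds in the core.

This paper gives that proof. We follow the strategy of Colliander and Jerrard [8], which reads the vortex velocity from the momentum flux outside the core. Two things must be supplied for fermions. The first is a sharp local energy bound for a theory whose variables are operators. The second is control of the shear stress, which is linear in a distortion of the Fermi sea while the energy is quadratic. We show that the linear part is a time derivative, up to negligible terms.

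Section 2 sets up the model and states the theorem. Sections 3 and 4 develop the local estimates. Sections 5 and 6 treat the energy and the motion, and the Appendix constructs initial states.

## 2) The Zero Temperature BdG Equation

We work in the plane with $\hbar=m=1$, $p=-i\nabla$ and $h=p^2/2-\mu$. For a kernel $k(x,x')$ we put $r=x-x'$ and $X=(x+x')/2$. Also $\langle x\rangle=(1+|x|^2)^{1/2}$ and $y^\perp=(-y_2,y_1)$. Momentum integrals include the factor $(2\pi)^{-2}$.

A spin-singlet state and its evolution are given by

$$
0\le\Gamma=\begin{pmatrix}\gamma&\alpha\\ \bar\alpha&1-\bar\gamma\end{pmatrix}\le1,\qquad
i\dot\Gamma=\left[\begin{pmatrix}h&\Pi\\ \bar\Pi&-h\end{pmatrix},\Gamma\right].\tag{2.1}
$$

Here $\alpha$ is a symmetric kernel and $\Pi(x,x')=2V(r)\alpha(x,x')$. As in [1], only the pairing channel is kept. We take $V$ to be a radial Schwartz function with $\hat V<0$, for example an attractive Gaussian of any strength.

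The uniform ground state $\Gamma_0$ has

$$
\hat\gamma_0=\tfrac12\Big(1-\frac hE\Big),\qquad \hat\alpha_0=\frac{\Delta}{2E},\qquad E=\sqrt{h^2+\Delta^2},\qquad (E+V)\alpha_0=0 .\tag{2.2}
$$

We fix any $\mu$ for which this gap equation has a radial solution $\Delta(p)>0$. Every $\mu>0$ qualifies, by the usual minimization over uniform states [10]. Iterating the equation shows that $\Delta$, $\hat\gamma_0$, $\hat\alpha_0$ and $E-h$ are Schwartz functions. Since $\hat\alpha_0>0$ and $\hat V<0$, the Perron–Frobenius argument gives $E+V\ge0$, with kernel spanned by $\alpha_0$.

The density per spin is $\rho_0=\int\hat\gamma_0$. The ground state moving with velocity $B$ and phase $\omega$, written $\Gamma_{B,\omega}$, has kernels $e^{iB\cdot r}\gamma_0$ and $\omega e^{2iB\cdot X}\alpha_0$.

Put $Q=\Gamma-\Gamma_0$ and $q=\gamma-\gamma_0$. We call $\Gamma$ *admissible* if $\langle p\rangle Q\langle p\rangle$ is trace class. Its energy per spin is

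$$
F(\Gamma)={\rm Tr}\,hq+\iint V(r)\big(|\alpha|^2-\alpha_0^2\big).\tag{2.3}
$$

Admissible data give global admissible solutions that conserve $F$. Indeed, multiplying a kernel by $V$ is an average of conjugations by $e^{ik\cdot x}$, so Picard iteration applies. The norm grows at most exponentially, because $\Gamma^2\le\Gamma$ implies $\|\langle p\rangle Q\|_2^2\le2\|\langle p\rangle Q\langle p\rangle\|_1$.

From now on $m$ denotes a normalized radial Gaussian. Define the order parameter, its phase and its velocity by

$$
\psi(y)=\|\alpha_0\|_2^{-2}\iint m(X-y)\alpha_0(r)\alpha(x,x'),\qquad \omega(y)=\frac{\psi}{|\psi|},\qquad v=\tfrac12{\rm Im}\,\bar\psi\nabla\psi ,\tag{2.4}
$$

with $\omega=1$ where $\psi=0$. Since $\|\alpha\|\le1$, all derivatives of $\psi$ are bounded.

The vorticity $\varpi_L$ at scale $L$ is defined by

$$\int\zeta\,d\varpi_L=\frac1\pi\int\zeta(y/L)\,{\rm curl}\,v\,dy .$$

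For a disc $\mathbb D$, let $\|\varpi\|_{\mathbb D}$ be the supremum of $\int\zeta\,d\varpi$ over 1-Lipschitz $\zeta$ vanishing outside $\mathbb D$. Unless a disc is specified, convergence of $\varpi_L$ means convergence in all these norms.

Take degrees $d_1,\dots,d_N=\pm1$ with $\sum d_j=0$, as finite energy requires. For distinct points $b_j$ set

$$
\kappa=\frac{\pi\rho_0}4,\qquad u_b(y)=\frac12\sum_j d_j\frac{(y-b_j)^\perp}{|y-b_j|^2},\qquad W(b)=-\kappa\sum_{j\ne k}d_jd_k\ln|b_j-b_k| .
$$

Kirchhoff's equations, which conserve $W$, are

$$
\frac{dz_j}{ds}=\frac12\sum_{k\ne j}d_k\frac{(z_j-z_k)^\perp}{|z_j-z_k|^2}.\tag{2.5}
$$

**Theorem.** *There is a finite core energy $\mathcal E_c$, depending only on $V$ and $\mu$, with the following properties. Let $z(s)$ solve (2.5) without collision on $[0,S]$. Consider admissible states $\Gamma_L$ with $\varpi_L\to\sum d_j\delta_{z_j(0)}$ as $L\to\infty$, and put*

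$$
\mathcal X_L=F(\Gamma_L)-N(\kappa\ln L+\mathcal E_c)-W(z(0)).
$$

*(i) Every such family has $\liminf\mathcal X_L\ge0$.*

*(ii) There is such a family with $\mathcal X_L\to0$.*

*(iii) There are constants $c,C>0$, depending on $V$, $\mu$ and the trajectory, such that if $\mathcal X_0=\limsup\mathcal X_L\le c$, then the solutions of (2.1) with data $\Gamma_L$ satisfy, for every $\mathbb D$,*

$$
\limsup_{L\to\infty}\ \sup_{0\le s\le S}\Big\|\varpi_L(t=L^2s)-\sum_jd_j\delta_{z_j(s)}\Big\|_{\mathbb D}\le C\mathcal X_0 .
$$

*In particular, when $\mathcal X_L\to0$ the vortices follow (2.5) up to the first collision.*

## 3) A Positive Energy Density

The operator $D=\gamma-\gamma^2-\alpha\bar\alpha$ is the upper diagonal block of $\Gamma-\Gamma^2$, so $D\ge0$. Using $E(1-2\gamma_0)=h$ and the gap equation, we can rearrange (2.3) exactly as

$$
F={\rm Tr}\,Eq^2+{\rm Tr}\,ED+\int dx'\,\langle\alpha(\cdot,x'),(E+V)\alpha(\cdot,x')\rangle ,\tag{3.1}
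$$

where $E+V$ acts on $r$ at fixed $x'$. This use of $E+V\ge0$ comes from [10,11]. We need a local version of it.

The operator $\mathcal K=-E^{-1/2}VE^{-1/2}$ is compact, and its largest eigenvalue is $1$ and is simple. Put $Y=(1-\mathcal K)^{1/2}E^{1/2}$, so that $Y^*Y=E+V$ and $Y\alpha_0=0$.

If $f$ is bounded on the spectrum and smooth near $0$, Taylor's formula writes $f(\mathcal K)$ as a polynomial in $\mathcal K$ plus $\mathcal K^nf_n(\mathcal K)\mathcal K^n$, with $f_n$ bounded. Hence $f(\mathcal K)$ preserves Schwartz functions, and $\langle r\rangle^M(f(\mathcal K)-f(0))\langle r\rangle^M$ is bounded for every $M$. In particular $f(\mathcal K)$ is bounded on $L^2(\langle x-y\rangle^{-M}dx)$, uniformly in $x'$ and $y$.

Define

$$
Z(x)=\big((E^{1/2}q)(x,\cdot),\,(Y\alpha)(x,\cdot)\big)\in L^2\oplus L^2,\qquad D_E(x)=(E^{1/2}DE^{1/2})(x,x),
$$

$$
e=m*\big(\|Z\|^2+D_E\big),\qquad \sigma_M=\langle\cdot\rangle^{-M}*e\qquad(M\ge10).\tag{3.2}
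$$

Then $e\ge0$ and $\int e=F$. We write $O(\sigma)$ for a quantity bounded by $C_M\sigma_M$ for every $M$, and omit $M$ when its value does not matter.

For kernels put $\|k\|^2_{y,M}=\iint\langle x-y\rangle^{-M}(|k|^2+|\nabla_xk|^2)$. Using $E_x^{1/2}k$ in place of $(k,\nabla_xk)$ gives an equivalent norm. The local distance from $\Gamma$ to a projection $\Gamma'$ is defined by

$$
{\rm dist}^2_{y,M}(\Gamma,\Gamma')=\|\gamma-\gamma'\|_{y,M}^2+\|\alpha-\alpha'\|_{y,M}^2+\int\langle x-y\rangle^{-M}D_E .
$$

The estimates in this section and the next are local. They apply to boosts of admissible states as well.

**Lemma 1.** ${\rm dist}^2_{y,M+4}(\Gamma,\Gamma_{0,\omega(y)})\le C\sigma_M(y)$.

*Proof.* The terms with $q$ and $D_E$ are immediate. Write $\alpha=c(x')\alpha_0(r)+\xi$, with $\xi(\cdot,x')\perp E\alpha_0$. Then $E^{1/2}\xi=f(\mathcal K)Y\alpha$, where $f(t)=(1-t)^{-1/2}$ for $t\neq1$ and $f(1)=0$. Thus $\|\xi\|_{y,M}^2\le C\sigma_M$.

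Symmetry of $\alpha$ gives

$$(c(x)-c(x'))\,\alpha_0(r)=\xi(x,x')-\xi(x',x).$$

Since $\alpha_0(0)>0$, this controls differences of $c$ between nearby points. Let $c_*$ be the mean of $c$ on the unit disc about $y$. Chaining short steps across a disc of radius $R$ costs at most a factor $CR^3$. Summing over dyadic $R$ gives

$$
\int\langle x-y\rangle^{-M-4}|c-c_*|^2\le C\sigma_M .
$$

Therefore $\|\alpha-c_*\alpha_0\|^2_{y,M+4}\le C\sigma_M$, and $|\psi(y)-c_*|\le C\sigma_M^{1/2}$.

If $\sigma_M\ge1$ we are done, because $\psi$ is bounded. Otherwise, take the expectation of $\alpha\bar\alpha=\gamma-\gamma^2-D$ in a Gaussian centred at $y$, and use $\gamma_0-\gamma_0^2=\alpha_0^2$. This gives $|c_*|=1+O(\sigma_M^{1/2})$, so $|c_*-\omega(y)|\le C\sigma_M^{1/2}$. ∎

Now we pass to a moving frame. To first order in $B$, the vector $Z$ of a moving ground state with local phase $\omega$ is

$$Z_B^\omega=\big(E^{1/2}(iB\cdot r\gamma_0),\ \omega Y(iB\cdot r\alpha_0)\big).$$

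A double commutator, followed by integration by parts with $\hat\alpha_0^2=\hat\gamma_0-\hat\gamma_0^2$, gives

$$
\|Z^\omega_B\|^2=\int E\,(B\cdot\nabla\hat\gamma_0)^2+\tfrac12\int\hat\alpha_0^2\,(B\cdot\nabla)^2E=\tfrac12\int h\,(B\cdot\nabla)^2\hat\gamma_0=\tfrac12\rho_0|B|^2 .
$$

Expanding the square therefore defines a vector field $\Lambda$ through

$$
e_B(y):=\int m(y-x)\big(\|Z-Z_B^{\omega(y)}\|^2+D_E\big)dx=e-B\cdot\Lambda+\tfrac12\rho_0|B|^2\ \ge0 .\tag{3.3}
$$

The triangle inequality also gives, for $|B|\le1$ and any $\omega$,

$$
e(y)^{1/2}\le(\rho_0/2)^{1/2}|B|+C|B|^2+C\,{\rm dist}_{y,M}(\Gamma,\Gamma_{B,\omega}).\tag{3.4}
$$

**Lemma 2.** *Let $\Gamma^B$ have kernels $e^{-iB\cdot r}\gamma$ and $e^{-2iB\cdot X}\alpha$, with $|B|\le1$ and $M\ge14$. Then*

$$
\sigma_M[\Gamma^B]\le C\big(\langle\cdot\rangle^{-M}*e_B+|B|^4+|B|^2\sigma_{M-4}\big).
$$

*Proof.* Work at a point $y$. By Lemma 1, freezing the phase in $e_B$ at $\omega=\omega(y)$ costs $C|B|^2\sigma_{M-4}$. As in that lemma, the right side then bounds the weighted integral of $D_E$ and the squared norms of $q-iB\cdot r\gamma_0$ and $\xi-i\omega B\cdot r\alpha_0$.

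It consequently bounds the squared norms of $\gamma-e^{iB\cdot r}\gamma_0$ and of

$$
\alpha-c(x')e^{iB\cdot r}\alpha_0=(\xi-i\omega B\cdot r\alpha_0)+i(\omega-c)B\cdot r\alpha_0-c\,(e^{iB\cdot r}-1-iB\cdot r)\alpha_0 .
$$

Multiplication by the boost phases is bounded in these norms. It turns $c(x')e^{iB\cdot r}\alpha_0$ into a function of $x'$ times $\alpha_0$, which $Y$ annihilates. ∎

## 4) Current and Stress

Let $\rho$, $j$ and $T_{ik}$ be the convolutions with $m$ of $\gamma(x,x)$, of ${\rm Re}(p\gamma)(x,x)$, and of

$$
{\rm Re}(p_i\gamma p_k)(x,x)-\int dr\,r_i\partial_kV(r)\int_0^1d\theta\,|\alpha(x+(1-\theta)r,x-\theta r)|^2 .
$$

Write $T^\circ$ for the traceless part of $T$. Equation (2.1) gives, for compactly supported divergence-free $\phi$,

$$
\partial_t\rho+{\rm div}\,j=0,\qquad \frac d{dt}\int\phi\cdot j=\int\nabla\phi:T^\circ .\tag{4.1}
$$

**Lemma 3.** *With $G$, $G'$, $G''$ and $\Xi$ all $O(\sigma^{1/2})$,*

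$$
\Lambda=\rho_0v+{\rm div}\,G+O(\sigma),\qquad j=\rho_0v+{\rm div}\,G'+O(\sigma),\tag{4.2}
$$

$$
T^\circ=\partial_t\Xi+\partial_i\partial_kG''_{ik}+O(\sigma).\tag{4.3}
$$

*Also $\rho-\rho_0=O(\sigma^{1/2}+\sigma)$, while $\nabla\psi$ and $1-|\psi|^2$ are $O(\sigma^{1/2})$.*

The form of (4.3) is modelled on the fluctuation–dissipation decompositions used for stochastic lattice gases [12].

*Proof.* **Linearization.** Consider linear forms $\ell(q,a)={\rm Re}({\rm Tr}\,kq+{\rm Tr}\,la)$ with Schwartz kernels $k,l$. Call $\ell$ *neutral* if $\ell(0,i\alpha_0)=0$. Write $\ell(y)$ for its value on $q$ and $a=\bar\omega(y)\alpha-\alpha_0$, with $k,l$ translated to $y$. The components of $\Lambda$ are neutral forms.

Let $R(y)$ be a real polynomial in such translated traces of $\gamma,\alpha,\bar\alpha$, invariant under constant phase rotations. The traces are bounded, so Lemma 1 gives

$$
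R(y)=R[\Gamma_0]+\ell_R(y)+O(\sigma),\tag{4.4}
$$

where the neutral form $\ell_R$ is the derivative of $R$ at $\Gamma_0$.

The same expansion holds for $\nabla R$ and $\partial_tR$. The new terms are of the types ${\rm Tr}\,l\gamma\Pi$ and ${\rm Tr}\,k\Pi\bar\alpha$, whose quadratic parts are bounded by the weighted norms.

It also holds for $\rho$, $j$ and $T$. In their kinetic parts substitute $\gamma=D+\gamma^2+\alpha\bar\alpha$. The terms with $D$, $q^2$ and $a\bar a$ are $O(\sigma)$. Each linear term contains $\gamma_0$ or $\alpha_0$, and so has a Schwartz kernel. This proves the last sentence of the lemma.

Every neutral $\ell$ equals $\ell_R$ for the polynomial

$$
R={\rm Re}\big({\rm Tr}\,kq+\bar\psi\,{\rm Tr}\,l\alpha-\tfrac12(1+|\psi|^2){\rm Tr}\,l\alpha_0\big)=O(\sigma^{1/2}).
$$

Applying (4.4) to the derivatives of $R$ gives

$$
(\ell\circ\partial_{X_i})(y)=\partial_iR+O(\sigma),\qquad(\ell\circ\partial_{X_i}\partial_{X_k})(y)=\partial_i\partial_kR+O(\sigma).\tag{4.5}
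$$

**The current.** Let $\ell$ be neutral and odd under spatial inversion. A translation-invariant $a$ is even, so on translation-invariant perturbations $\ell=\int f\hat q$, with $f$ an odd Schwartz function.

Let $K$ have Weyl symbol $m(X-y)f(p)$. After rotating the phase $\omega(y)$ away, consider

$$\tfrac12{\rm Re\,Tr}\,K(1-2\Gamma_0)(\Gamma-\Gamma^2).$$

This is $O(\sigma)$, because $\Gamma-\Gamma^2\ge0$ has diagonal blocks $D$ and $\bar D$. Its quadratic part is $O(\sigma)$ too. So its linear part $\ell_c$ satisfies $\ell_c(y)=O(\sigma)$. On translation-invariant perturbations,

$$\ell_c=\tfrac12\int f\,{\rm tr}\,\hat Q=\tfrac12\int f(p)\big(\hat q(p)-\hat q(-p)\big)=\ell .$$

The symmetrized kernels of $\ell-\ell_c$ therefore integrate to zero over $X$. Hence $\ell-\ell_c=\sum_i\ell_i\circ\partial_{X_i}$ for some forms $\ell_i$. Each $\ell_i$ is a neutral form plus a multiple of the linearization of ${\rm Im}\,\psi$, and the gradient of the latter is the linearization of $2v$. By (4.5),

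$$\ell(y)=c\cdot v+{\rm div}\,O(\sigma^{1/2})+O(\sigma)$$

for a constant vector $c$.

To find $c$, evaluate the forms on the infinitesimal boost $(iB\cdot r\gamma_0,\,2iB\cdot X\alpha_0)$. There $\ell_c$ and the gradients of neutral forms vanish, while $v=B$ and $\Lambda=j=\rho_0B$. This proves (4.2).

**The stress.** Even, translation-invariant perturbations that preserve $D=0$ to first order have $\hat q=(\Delta/E)\tau$ and ${\rm Re}\,\hat a=(h/E)\tau$, with $\tau(p)$ real and even. On them (2.1) linearizes to Anderson's pseudospin equation [13],

$$
\partial_t\,{\rm Im}\,\hat a=-2\mathcal A\tau,\qquad \mathcal A=E+\frac hEV\frac hE=\frac hE(E+V)\frac hE+\frac{\Delta^2}E .
$$

The last expression shows that $\mathcal A\ge0$ has no kernel. It is a relatively compact perturbation of $E$, so it is invertible. Its inverse commutes with rotations. It preserves Schwartz functions, as one sees by iterating $\tau=E^{-1}\big(\mathcal A\tau-(h/E)V(h/E)\tau\big)$.

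On these perturbations the linearized $T^\circ$ equals $\int t\,\tau$, where the components of $t$ are Schwartz functions of angular momentum $\pm2$. Set

$$
\hat g=\mathcal A^{-1}t,\qquad \Xi(y)=-\tfrac12{\rm Im}\Big(\bar\psi(y)\iint m(X-y)g(r)\alpha(x,x')\Big).
$$

Since $g\perp\alpha_0$, the linearization of $\partial_t\Xi$ on these perturbations is $\int\hat g\mathcal A\tau=\int t\,\tau$.

Let $\ell$ be the linear part of a component of $T^\circ-\partial_t\Xi$. This quantity vanishes at $\Gamma_0$, and it is even under both inversion and complex conjugation. The kernels of $\ell$ can therefore be taken real, and even in $X$ and $r$ separately.

On translation-invariant perturbations $\ell=\int(f_1\hat q+f_2{\rm Re}\,\hat a)$, and we have just arranged that $f_1\Delta+f_2h=0$. Thus $(f_1,f_2)=\lambda\,(h,-\Delta)/E$, where $\lambda=(f_1h-f_2\Delta)/E$ is a Schwartz function. This is also the restriction of the linear part of ${\rm Tr}\,K'D$, where $K'$ has symbol $m(X-y)\lambda(p)$. That linear part is $O(\sigma)$, and we subtract it.

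The remaining kernels are even in $X$ and integrate to zero over $X$. They are therefore second $X$-derivatives of real Schwartz kernels. Real kernels define neutral forms, so (4.5) gives (4.3). ∎

## 5) The Energy of a Vortex

We adapt the growing-disc construction of Jerrard and Sandier [14]. Write $\mathbb D_R$ for the disc of radius $R$ about the origin.

**Lemma 4.** *Let $R\to\infty$ along a sequence of admissible states with $F=o(R^{1/2})$. Suppose $\|\varpi_R-d\,\delta_0\|_{\mathbb D_1}\to0$ with $d\neq0$. Then*

$$\liminf\Big(\int_{\mathbb D_R}e-\kappa\ln R\Big)\ge-C_0,$$

*where $C_0$ depends only on $V$ and $\mu$.*

*Proof.* Choose a maximal 1-separated set $y_1,\dots,y_n$ among the points of $\mathbb D_{R/2}$ where $|\psi|\le\frac12$. By Lemma 1, $\sigma\ge c>0$ near each $y_i$, so $n=o(R^{1/2})$. Away from the unit discs about these points, and inside $\mathbb D_{R/2}$, we have

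$$v=\tfrac12\nabla\arg\psi+O(\sigma).\tag{5.1}$$

Start with discs of a large fixed radius $r_*$ about the $y_i$. Dilate them at a common rate. Whenever two meet, replace them by one containing both, whose radius is the sum of theirs. Stop when the radii sum to $R/100$. The discs sweep out at most $2n$ disjoint annuli, all at distance at least $r_*$ from the $y_i$.

The radii in $(R/8,R/4)$ whose circles about $0$ miss the final discs have measure at least $R/10$. Test $\varpi_R$ with a radial function whose slope is constant on those radii and zero elsewhere. By (5.1), the mean winding number of $\psi$ on these circles tends to $d$. So one of them has nonzero winding number, and in particular $n\ge1$.

At every stage, some disc inside that circle has nonzero winding number. Keep the annuli inside it that have nonzero winding number. Their radii satisfy

$$\sum\ln(r_2/r_1)\ge\ln\frac{R}{100nr_*}.$$

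On each such annulus let $B$ be azimuthal, directed with the winding, and of size

$$|B|=\frac{\min(1,\varrho-r_1,r_2-\varrho)}{2\varrho}$$

at radius $\varrho$. Put $B=0$ elsewhere. Equation (5.1) gives

$$
\rho_0\int\big(B\cdot v-\tfrac12|B|^2\big)\ge\kappa\ln\frac R{100nr_*}-\frac{Cn}{r_*}-C\int|B|\sigma .\tag{5.2}
$$

We reserve part of the energy to pay for errors. Let

$$w=\tfrac12\big(1+\min_i|y-y_i|\big)^{-1/2},\qquad I=\int_{\mathbb D_{3R/4}}w\sigma .$$

Then $I\ge cn$. Since $w(y)\le C\langle y-y'\rangle^{1/2}w(y')$, we also have $\int_{\mathbb D_R}we\ge cI-o(1)$.

For the rest of the energy, use (3.3) with $B/(1-w)$ in place of $B$:

$$
(1-w)e\ge B\cdot\Lambda-\tfrac12\rho_0|B|^2-\rho_0w|B|^2 .
$$

Insert (4.2) and integrate by parts. The errors are $\int|B|\sigma$, $\int|\nabla B|\sigma^{1/2}$ and $\int w|B|^2$.

On an annulus $\min_i|y-y_i|\le2\varrho$. Consequently

$$
|B|\le Cr_*^{-1/2}w,\qquad \int w|B|^2\le Cnr_*^{-1/2},\qquad\int\frac{|\nabla B|^2}w\le Cnr_*^{-1/2}.
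$$

By Cauchy–Schwarz, all errors, including those in (5.2), total at most $Cr_*^{-1/4}I$. For $r_*$ large they are absorbed by the reserve, leaving

$$
\int_{\mathbb D_R}e\ge\kappa\ln R-\kappa\ln(100nr_*)+c'n-o(1).
$$

The terms involving $n$ are bounded below. ∎

Define $\mathcal E_c$ to be the infimum of the lower limit in Lemma 4 over all sequences with $d=1$. Complex conjugation shows that $d=-1$ gives the same number. Lemma 4 gives $\mathcal E_c>-\infty$, and the Appendix shows that $\mathcal E_c<\infty$. By a diagonal choice, some sequence attains it.

We next consider the flow outside the cores. Suppose that $F=o(L^{1/2})$, that $\varpi_L\to\sum d_j\delta_{b_j}$, and that $\int_{L\Omega}e$ stays bounded for an open set $\Omega$ away from the $b_j$.

Along a subsequence, $Lv(L\,\cdot)$ converges weakly in $L^2_{\rm loc}(\Omega)$ to a field $U$. By (4.2), $L\Lambda(L\,\cdot)$ and $Lj(L\,\cdot)$ converge to $\rho_0U$ as distributions. The first convergence is also weak in $L^2(\Omega)$, since (3.3) gives $|\Lambda|^2\le2\rho_0e$. Hence

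$$
\liminf\int_{L\Omega}e\ge\frac{\rho_0}2\int_\Omega|U|^2,\qquad \int\nabla^\perp\zeta\cdot(U-u_b)=0 .\tag{5.3}
$$

The second relation holds for compactly supported Lipschitz $\zeta$ with $\nabla\zeta$ supported in $\Omega$. It expresses the convergence of the vorticity.

Let $\Omega_\eta$ be the plane with discs of radius $\eta$ about the $b_j$ removed. Green's formula gives

$$
\frac{\rho_0}2\int_{\Omega_\eta}|u_b|^2=N\kappa\ln\frac1\eta+W(b)+o_\eta(1).\tag{5.4}
$$

The same formula holds for unequal radii, with $\sum_j\ln(1/\eta_j)$ in place of $N\ln(1/\eta)$.

Each removed disc carries energy at least $\kappa\ln(\eta L)+\mathcal E_c-o(1)$. So if $\mathcal X$ is the upper limit of $F-N(\kappa\ln L+\mathcal E_c)-W(b)$, then

$$
\limsup\int_{L\Omega_\eta}e\le\mathcal X+W(b)+N\kappa\ln\frac1\eta .\tag{5.5}
$$

To prove (i), pass to a subsequence on which $\mathcal X_L$ is bounded above and tends to its lower limit. If there is none, there is nothing to prove. Write $u_b=\nabla^\perp\mathcal G$, with $\mathcal G=\frac12\sum d_j\ln|y-b_j|$, and take $\Omega=\{|\mathcal G|<k\}$.

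Truncations of $\mathcal G$ are limits of test functions allowed in (5.3), since $\mathcal G=O(1/|y|)$ at infinity. Thus $\int_\Omega u_b\cdot(U-u_b)=0$, and so $\int_\Omega|U|^2\ge\int_\Omega|u_b|^2$.

As $k\to\infty$, each hole in $\Omega$ lies between two discs about $b_j$ whose radii have ratio tending to one. Adding the core bounds on the smaller discs and using (5.4) proves (i).

## 6) The Equation of Motion

We now prove (iii). Put $s=t/L^2$.

We use the compactness theorem of Jerrard and Soner [15]. In our notation, it says that if

$$\int\big(|\nabla\psi|^2+(1-|\psi|^2)^2\big)\le C\ln L,$$

then $\varpi_L$ is precompact in $\|\cdot\|_{\mathbb D}$, and every limit is a finite sum of point masses with integer weights. Its hypothesis holds at all times, by Lemma 3 and conservation of $F$.

**Locating the vortices.** Choose $r_0$ so that the $z_j(s)$ stay at least $10r_0$ apart. Take $\mathbb D$ to contain their $10r_0$-neighbourhoods. Let $s_L$ be the first time at which $\|\varpi_L-\sum d_j\delta_{z_j}\|_{\mathbb D}=r_0$, or $S$ if there is no such time.

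Consider any limit of $\varpi_L$ along a convergent sequence of times not exceeding $s_L$. Testing with $(2r_0-|y-z_j|)_+$ shows that it has an atom within $2r_0$ of each $z_j$. By Lemma 4 each atom costs $\kappa\ln L-O(1)$, so there are no others. Testing with $\min(2r_0,(4r_0-|y-z_j|)_+)$ shows that the weights are the $d_j$. If the atoms are at $b_j$, the norm above tends to $\sum|b_j-z_j|$.

Thus, uniformly for $s\le s_L$, the vorticity is within $o(1)$ of $N$ atoms with the original degrees. By (5.5), the energy outside any fixed macroscopic neighbourhoods of these atoms is uniformly bounded.

Take $\phi=\nabla^\perp\chi$, where $\chi$ is smooth, is supported near the $j$th vortex, and is linear in a neighbourhood of it. Equations (4.1) and (4.2) give

$$
-\pi\rho_0\Big[\int\chi\,d\varpi_L\Big]_{s_1}^{s_2}=\int_{s_1}^{s_2}ds\int\nabla\phi(y):L^2T^\circ(L^2s,Ly)\,dy+o(1).\tag{6.1}
$$

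The cores do not meet the support of $\nabla\phi$.

In macroscopic variables, (4.3) reads

$$L^2T^\circ=\partial_s\Xi+\partial_i\partial_kG''_{ik}+O(L^2\sigma).$$

Away from the cores $\Xi$ and $G''$ are $O(1/L)$ in $L^2$, and $L^2\sigma$ is bounded in $L^1$. The right side of (6.1) is therefore at most $C|s_2-s_1|+o(1)$ in size.

Along a subsequence, then, $s_L\to s_*$, and the vorticity converges uniformly in time to $\sum d_j\delta_{b_j(s)}$. The paths $b_j$ are Lipschitz on $[0,s_*]$, with $b(0)=z(0)$. Conservation of $F$ and of $W(z)$ shows that (5.5) holds at time $s$ with

$$
\mathcal X(s)=\mathcal X_0+W(z(s))-W(b(s))\le\mathcal X_0+C|b(s)-z(s)| .\tag{6.2}
$$

**Identifying the flow.** Take weak limits in space and time, away from the paths. The rescaled energy $L^2e$ tends to a measure $\mathfrak e$, and $Lv$ tends to a field $U$. As before, $Lj$ and $L\Lambda$ tend to $\rho_0U$. Since $\rho\to\rho_0$ locally in $L^1$, the continuity equation gives ${\rm div}\,U=0$.

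For almost every $s$, the function $U_1-iU_2$ is therefore holomorphic away from the $b_j$, and the circulations of $U$ are $\pi d_j$. By (5.5) and Fatou's lemma,

$$\frac{\rho_0}2\int_{\Omega_\eta}|U|^2\le N\kappa\ln\frac1\eta+C .$$

The poles are thus simple. The circulations fix the imaginary parts of the residues, and these already exhaust the logarithm, so the real parts vanish. The difference between $U$ and $u=u_{b(s)}$ is then entire and square integrable. Hence $U=u$.

By (3.3), (5.4) and (5.5), the measure $\nu=\mathfrak e-\frac12\rho_0|u|^2\,dy\,ds$ satisfies

$$
\nu\ge0,\qquad \nu(J\times\mathbb R^2)\le\int_J\mathcal X(s)\,ds\tag{6.3}
$$

for every time interval $J$.

**Identifying the stress.** Let $\mathcal T$ be a distributional limit of $L^2T^\circ$. Fix a vector $\beta$ and put $B=\beta/L$. Galilean covariance gives the exact identity

$$
T[\Gamma]=T[\Gamma^B]+B\otimes j+j\otimes B-\rho\,B\otimes B .
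$$

Up to a constant phase rotation, $\Gamma^B$ solves (2.1) in a frame moving with velocity $B$. So (4.3) holds for it with $\partial_t+B\cdot\nabla$ in place of $\partial_t$. The derivative terms again vanish in the limit.

By Lemma 2, the remainder is controlled by the limit of $L^2e_B$, which is $\nu+\frac12\rho_0|u-\beta|^2$. Hence, as measures,

$$
\big|\mathcal T-\rho_0(\beta\otimes u+u\otimes\beta-\beta\otimes\beta)^\circ\big|\le C\big(\nu+|u-\beta|^2\big),
$$

with $C$ independent of $\beta$. The field $u$ is continuous away from the paths. We may therefore use a fine partition of unity, choosing $\beta$ to be a value of $u$ on each patch. This gives

$$
\big|\mathcal T-\rho_0(u\otimes u)^\circ\big|\le C\nu .\tag{6.4}
$$

**Kirchhoff's law.** Let $\nabla\chi=n$ near $b_j$, and let $w_j$ be the right side of (2.5) evaluated at $b$. Away from the vortices ${\rm div}(u\otimes u)=\nabla|u|^2/2$. Integrating by parts outside a small circle about $b_j$, with outward normal $\hat r$, gives

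$$
\int\nabla\phi:u\otimes u=\oint\Big(\tfrac12|u|^2\,\phi\cdot\hat r-(\phi\cdot u)(u\cdot\hat r)\Big)=-\pi d_j\,n\cdot w_j .
$$

In the last step we shrink the circle. Only the cross term between the field of the $j$th vortex and $w_j$ survives.

Insert this and (6.4) into (6.1), and use (6.2) and (6.3). For almost every $s$,

$$
|\dot b_j-w_j|\le C\mathcal X(s)\le C\big(\mathcal X_0+|b-z|\big).
$$

Gronwall's inequality yields $|b-z|\le C\mathcal X_0$. For small $\mathcal X_0$ the threshold $r_0$ is never reached, so $s_L=S$ for large $L$. Every subsequence has a further subsequence to which this argument applies, and (iii) follows. ∎

## Discussion

In ordinary units, a vortex and an antivortex a large distance $\ell$ apart translate together at speed $\hbar/(2m_f\ell)$, where $m_f$ is the fermion mass. This is the behaviour that [1] used to distinguish first-order from second-order dynamics. Equation (2.5) is also the law obtained from the Gross–Pitaevskii equation with mass $2m_f$ [8,9]. It can be written

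$$\pi\rho_0d_j\dot z_j^\perp=\nabla_jW,$$

so the Magnus force involves the full density and has no accompanying drag at this order.

The core enters only through the number $\mathcal E_c$. We never need a minimizing core to be unique, axially symmetric or gapped. Bound states in the core could disturb the outer flow only by releasing energy into it, and (6.3) limits that energy. Part (iii) shows that a small initial excess energy changes the trajectories by at most a proportional amount.

The theorem concerns the planar BdG equation with total degree zero. It does not derive that equation from the many-body problem, and it gives no convergence rate in $L$. The constants depend on $V$ and $\mu$, so it does not address the joint limit of weak coupling and large separation, where core dissipation may compete. Part (iii) applies to pure and mixed states alike, but the states constructed for (ii) need not be pure.

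## Appendix. Preparing the Vortices

**Reference states.** Let $\Psi$ be smooth, with $|\Psi|\le1$ and bounded gradient. Define the pair wavefunction

$$\Phi(x,x')=\Psi(X)g_0(r),\qquad \hat g_0=\frac{\Delta}{E+h}.$$

Let $\Gamma[\Psi]$ be the projection onto the graph $\{(\Phi f,f)\}$, so that

$$\gamma=\Phi(1+\bar\Phi\Phi)^{-1}\bar\Phi,\qquad \alpha=\Phi(1+\bar\Phi\Phi)^{-1}.$$

It is admissible when $\Psi-1$ has compact support. Also $\Gamma[\omega e^{2iB\cdot X}]=\Gamma_{B,\omega}$.

All iterated commutators of $x$ with $\Phi$ are bounded, and hence so are those with $(1+\bar\Phi\Phi)^{-1}$. These operators are therefore bounded on polynomially weighted spaces, and the kernels of $\Gamma[\Psi]$ decay faster than any power of $r$ in the local norms. The resolvent identity gives

$$
{\rm dist}^2_{y,M}(\Gamma[\Psi],\Gamma[\Psi'])\le C\int\langle x-y\rangle^{-M}\big(|\Psi-\Psi'|^2+|\nabla\Psi-\nabla\Psi'|^2\big).\tag{A.1}
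$$

Suppose $\Psi=e^{i\Theta}$ outside the cores, with $|\nabla\Theta|\le C/\varrho$ and $|\nabla^2\Theta|\le C/\varrho^2$, where $\varrho$ is the distance to the nearest vortex. Compare $\Theta$ with its tangent plane at $y$. Then (A.1) and (3.4) give

$$
e\le\tfrac18\rho_0|\nabla\Theta|^2+C\langle\varrho\rangle^{-3}.\tag{A.2}
$$

A vortex–antivortex pair at separation $10R$, with its phase cut off far away, shows that $\mathcal E_c<\infty$.

**Optimal cores.** Take a sequence $\Gamma_n$ attaining $\mathcal E_c$, with scales $R=R_n$. Put $B(y)=y^\perp/(2|y|^2)$.

Apply the definition of $\mathcal E_c$ at scale $\eta'R$, for any fixed $\eta'<1$. The annulus $\eta'R<|y|<R$ then carries energy at most $\kappa\ln(1/\eta')+o(1)$. Equation (5.3), with $\zeta$ a truncated logarithm, shows that $\int B\cdot\Lambda$ over this annulus tends to $2\kappa\ln(1/\eta')$. By (3.3), the annulus has energy $\kappa\ln(1/\eta')+o(1)$, and

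$$\int_{\eta'R<|y|<R}e_{B(y)}(y)\,dy\to0 .$$

Fix a small $\eta$ and let $\mathbb A=\{\eta R/2<|y|<R/2\}$. Lemmas 1 and 2 show that at each $y\in\mathbb A$, the state $\Gamma_n$ is within a distance $\epsilon(y)$ of a ground state with velocity $B(y)$. Here we may take $\epsilon\ge R^{-2}$, and

$$
\int_{\mathbb A}\epsilon^2\to0,\qquad\sup_{\mathbb A}\epsilon\to0 .\tag{A.3}
$$

In particular $|\psi|>\frac12$ on $\mathbb A$, and $\omega=e^{i(\theta+\varphi)}$, where $\theta$ is the polar angle and $|\nabla\varphi|\le C\epsilon$. The function $\varphi$ is single-valued, since its circulation is a multiple of $2\pi$ and is small on some circle.

Cut $\varphi$ off to its mean value across $R/4<|y|<R/2$, and continue it as a constant. By Poincaré's inequality we still have $\int|\nabla\varphi|^2\to0$.

**Assembly.** Fix $n$ and let $L\gg R$. Write $z_j=z_j(0)$ and set

$$\Theta(y)=\sum_jd_j\,(\theta+\varphi)(y-Lz_j).$$

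Within distance $2R$ of each vortex, flatten the contribution of the others to a constant. At $|y|\sim L^2$, cut the total phase off to zero, which is possible because $\sum d_j=0$. Both changes cost $o(1)$ as $L\to\infty$.

Put $\Psi=e^{i\Theta}$, cut off smoothly to zero between distances $0.6\eta R$ and $0.5\eta R$ from each vortex. Call the region at distance more than $3\eta R/4$ from all the vortices the *exterior*. Equations (A.1), (A.2) and (5.4) give

$$
\int_{\rm exterior}e[\Gamma[\Psi]]\le N\kappa\ln\frac{L}{3\eta R/4}+W(z)+o_n(1)+o_L(1).\tag{A.4}
$$

The contribution of $\varphi$ is $o_n(1)$ by Cauchy–Schwarz, since $\eta$ is fixed.

For $j\le N$, let $\Gamma_j$ now denote a copy of the chosen core translated to $Lz_j$. Conjugate it if $d_j=-1$, and rotate its phase to match $\Psi$. Put $\Gamma_{N+1}=\Gamma[\Psi]$.

At distances between $3\eta R/4$ and $R/5$ from the vortex, $\Psi$ is the phase of the order parameter of $\Gamma_j$. By (A.1), with a larger weight exponent, $\Gamma_j$ and $\Gamma[\Psi]$ are there within $C\epsilon$ of the same moving ground state. They are thus within $C\epsilon$ of each other.

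Choose smooth functions with $\sum_{j=1}^{N+1}\zeta_j^2=1$. For $j\le N$, let $\zeta_j$ equal $1$ within distance $\eta R$ of $Lz_j$ and vanish beyond $R/8$. A logarithmic profile gives $\sum\int|\nabla\zeta_j|^2\le C/|\ln\eta|$. The state

$$\Gamma=\sum_j\zeta_j\Gamma_j\zeta_j$$

is admissible, and satisfies

$$
\Gamma-\Gamma[\Psi]=\sum_{j\le N}\zeta_j(\Gamma_j-\Gamma[\Psi])\zeta_j-\tfrac12\sum_j[\zeta_j,[\zeta_j,\Gamma[\Psi]]],
$$

$$
\Gamma-\Gamma^2=\sum_j\zeta_j(\Gamma_j-\Gamma_j^2)\zeta_j+\sum_{j<k}P_{jk}^*P_{jk},\qquad P_{jk}=\zeta_k\Gamma_j\zeta_j-\zeta_j\Gamma_k\zeta_k .
$$

Consider the exterior first. The first identity shows that $Z$ differs from its value for $\Gamma[\Psi]$ by $O(\epsilon)$ in the local norm, because the double commutators are $O(R^{-2})$. In the second identity, replace each $\Gamma_j$ in $P_{jk}$ by $\Gamma[\Psi]$. This gives

$$m*D_E\le C\Big(\epsilon^2+\sum_j|\nabla\zeta_j|^2\Big).$$

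Beyond distance $R/5$ from the vortices, both changes decay faster than any power of the distance. By (A.3) and Cauchy–Schwarz, the exterior energy of $\Gamma$ exceeds (A.4) by at most $C/|\ln\eta|+o_n(1)$.

In the interior we use the identity

$$
\|Z\|^2+D_E=\big[E^{1/2}(\gamma-\gamma_0\gamma-\gamma\gamma_0+\gamma_0^2)E^{1/2}\big](x,x)+\int\big(|Y\alpha|^2-|E^{1/2}\alpha|^2\big)dx' .
$$

The kernels of $E^{1/2}$ and $\gamma_0$ decay rapidly off the diagonal, and $Y-E^{1/2}$ is localized in $r$. So $e(y)$ depends on distant parts of the state only through rapidly decaying tails. The kernels of $\Gamma$ and $\Gamma_j$ agree within distance $\eta R$ of the vortex, and their kinetic energies in any unit disc are $O(R^{1/2})$. The interior energies of the two states therefore differ by $o_n(1)$. Each interior disc contributes

$$\kappa\ln(3\eta R/4)+\mathcal E_c+o_n(1).$$

Adding the pieces gives

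$$
\limsup_{L\to\infty}\mathcal X_L\le\frac C{|\ln\eta|}+o_n(1).
$$

For fixed $\eta$ and $n$, (A.1) shows that $Lv(L\,\cdot)\to u_z$ locally in $L^1$, so the vorticity has the required limit. Let $L\to\infty$, then $n\to\infty$, then $\eta\to0$, and choose a diagonal family. Together with (i), this proves (ii). ∎
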